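\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,mdframed}
\usepackage[margin=27mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\intcone}{intcone}
\DeclareMathOperator{\spt}{sp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Breaking the factor two in the integer Carath\'eodory theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The columns of $W\in\Z^{m\times n}$ form a Hilbert basis if every integer point of their cone is a nonnegative integer combination of them. For pointed cones, Seb\H{o} showed in 1990 that $2m-2$ columns always suffice for such a combination.

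We prove that $(2-\delta)m$ columns suffice, where $\delta>0$ is an absolute constant. The bound holds for every integer point of the cone and does not depend on the entries of $W$. It disproves the conjecture that the factor two is asymptotically optimal.
\end{abstract}

\section{Introduction}

The \emph{cone} and the \emph{integer cone} of a matrix $W\in\Z^{m\times n}$ are
\[
\cone(W)=\{Wx: x\in\R^n_{\ge0}\},\qquad \intcone(W)=\{Wx: x\in\Z^n_{\ge0}\}.
\]
Bach, Eisenbrand, Rothvoss and Weismantel~\cite{BERW} decide forall-exist statements of the form ``every $b\in Q\cap\Z^m$ lies in $\intcone(W)$'' in pseudopolynomial time, for convex $Q$ and fixed $m$. Their witness for $b$ consists of $m$ columns, supplied by Carath\'eodory's theorem, and a correction whose size depends on the entries of $W$. They single out the case $Q=\cone(W)$, that is, the statement
\begin{equation}\label{eq:hilbert}
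\forall\, b\in\cone(W)\cap\Z^m\quad \exists\, x\in\Z^n_{\ge0}:\quad Wx=b .
\end{equation}
If~\eqref{eq:hilbert} is true, the columns of $W$ form a \emph{Hilbert basis}. This property underlies total dual integrality~\cite{Schrijver} and the theory of normal polytopes.

How sparse can the witness in~\eqref{eq:hilbert} be? Let $\spt(b)$ be the least number of nonzero entries of a solution $x$. The \emph{integer Carath\'eodory rank} $\mathrm{CR}(m)$ is the largest value of $\spt(b)$ over all Hilbert bases of pointed cones in $\R^m$ and all integer points $b$ of these cones. Cook, Fonlupt and Schrijver~\cite{CFS} proved $\mathrm{CR}(m)\le 2m-1$. Seb\H{o}~\cite{Sebo} improved this to $2m-2$ for $m\ge2$ and conjectured that $m$ columns suffice. Bruns, Gubeladze, Henk, Martin and Weismantel~\cite{BGHMW} refuted this by showing $\mathrm{CR}(m)\ge\lfloor 7m/6\rfloor$. Gubeladze~\cite{Gub} later conjectured that the ratio between rank and dimension tends to $2$. To our knowledge, Seb\H{o}'s upper bound has not been improved.

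\subsubsection*{Contributions}

We show that the ratio stays away from $2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. If $W\in\Z^{m\times n}$ satisfies~\eqref{eq:hilbert} and $\cone(W)$ is pointed, then every $b\in\cone(W)\cap\Z^m$ is a nonnegative integer combination of at most $(2-\delta)m$ columns of $W$.
\end{theorem}

\noindent This has three consequences, which are derived in Section~\ref{sec:cons}.
\begin{enumerate}[i)]
\item The limit of $\mathrm{CR}(m)/m$ lies in $[7/6,\,2-\delta]$, so Gubeladze's conjecture is false.
\item A totally dual integral system describing a full-dimensional polyhedron in $\R^m$ has integral optimal dual solutions with at most $(2-\delta)m$ nonzero entries.
\item For a normal polytope $P$ of dimension $d$, each lattice point of a dilate of $P$ has a decomposition that uses at most $(2-\delta)(d+1)$ distinct lattice points of $P$.
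\end{enumerate}
The constant $\delta$ produced by the proof is extremely small. The theorem improves the growth rate of the bound, and it gives nothing new in moderate dimensions.

\subsubsection*{Comparison with the known bounds}

The closest earlier result is due to Aliev, Henk, Hogan, Kuhlmann and Oertel~\cite{AHHKO}. They show that $\lfloor 3m/2\rfloor$ columns suffice for all $b$ outside a set of density zero. That result concerns points far out in the cone, where coefficients can be changed by large amounts. Theorem~\ref{thm:main} has no exceptional set. Other bounds depend on the entries or subdeterminants of the data~\cite{AHHKO,ES}, or apply to special polyhedra~\cite{GR}.

We start from the linear program used in~\cite{CFS,Sebo}. The main external tool is the partial colouring lemma of Lovett and Meka~\cite{LM}. We also use Riesz products, a classical device from the theory of lacunary series~\cite{Rudin}. Lemma~\ref{lem:cover} adapts known arguments on volume-maximizing subsets and sampling~\cite{AB,Clarkson,Cohen}.

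\section{An overview, and the last step of the proof}

We write $\{y\}=y-\lfloor y\rfloor$, and $\langle y\rangle$ for the representative of $y$ modulo $1$ in $[-\frac12,\frac12)$. The bracket $[\,\cdot\,]$ is $1$ if the enclosed condition holds and $0$ otherwise.

Let $W$ and $b$ be as in Theorem~\ref{thm:main}. After deleting zero columns and passing to the lattice of integer points in the span of $W$, we can assume that $W$ has rank $m$. The program $\max\{\one^T\lambda: W\lambda=b,\ \lambda\ge0\}$ is bounded because the cone is pointed. An optimal basis and its dual solution give linearly independent columns $h_1,\dots,h_m$, a vector $\lambda\in\R^m_{\ge0}$ and a linear function $\deg$ with
\[
b=\sum_i\lambda_ih_i,\qquad \deg h_i=1,\qquad \deg w\ge1\ \text{ for every column $w$}.
\]

\begin{lemma}[cf.~\cite{CFS,Sebo}]\label{lem:round}
If $b=\sum_e y_ew_e$ with real $y_e\ge0$ and columns $w_e$, not necessarily distinct, then
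\[
\spt(b)\le\sum_e\big([y_e\ge1]+\{y_e\}\deg w_e\big).
\]
\end{lemma}
\begin{proof}
The vector $\sum_e\{y_e\}w_e$ is an integer point of the cone. By~\eqref{eq:hilbert} it is a sum of columns, and the number of summands is at most its degree.
\end{proof}

For the coefficients $\lambda$ this gives $\spt(b)\le2m-1$. If that bound is nearly attained, then almost all $\lambda_i$ lie just below an integer, and the remainder $\sum_i\{\lambda_i\}h_i$ is a sum of almost $m$ columns $g_j$. We express the $g_j$ in the basis $h_1,\dots,h_m$. The reductions of Section~\ref{sec:red} show that, on a subspace of small codimension, the resulting matrix is a sparse matrix with bounded denominators plus a small error. The rows $\ell_1,\dots,\ell_m$ of the error determine whether a coefficient lies just above or just below an integer. We are then left with the following problem.

\begin{mdframed}
Given linear forms $\ell_1,\dots,\ell_m$, find either a large subspace on which they cancel in pairs, or a point $v$ at which $\sum_i\langle\ell_i(v)\rangle$ is at least a constant times $m$.
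\end{mdframed}

\noindent In the first case we can make the fractional parts in Lemma~\ref{lem:round} small. In the second case we find a lattice point that is profitable to split off from $b$. We solve this problem now.

\begin{theorem}\label{thm:dich}
Let $\ell_1,\dots,\ell_m$ be linear forms on a finite-dimensional real vector space $V$, and let $0<\rho\le1$ and $0<\theta<\frac14$. Call $i$ \emph{critical} at $v\in V$ if $\ell_i\neq0$ and $\ell_i(v)$ is within distance $\theta$ of $\frac12\Z$. Then one of the following holds.
\begin{enumerate}[(a)]
\item There are disjoint pairs of indices and a subspace of codimension at most $\rho m$ on which the two forms of each pair sum to zero and every unpaired form vanishes.
\item Some $v\in V$ satisfies
\[
\frac12\sum_i\langle\ell_i(v)\rangle-\#\{i: i\text{ critical at }v\}\ \ge\ \Big(\frac{\rho^2}{8\pi}-9\theta\Big)m .
\]
\end{enumerate}
\end{theorem}

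\begin{proof}
Choose a maximal collection of disjoint pairs $\{i,i'\}$ with $\ell_i=-\ell_{i'}$. If the unpaired forms have rank at most $\rho m$, then (a) holds. Otherwise, fix a norm on the dual space and pick a shortest form from each parallel class of nonzero unpaired forms. Among these, choose a linearly independent family $(\ell_a)_{a\in B}$ with $|B|\ge\rho m$.

Let $G$ be the closure of $\{(\ell_i(v))_i: v\in V\}$ in $(\R/\Z)^m$. An integer vector $\nu$ defines the trivial character of $G$ exactly if $\sum_i\nu_i\ell_i=0$. Hence
\[
\prod_{a\in B}\big(1+\rho\sin 2\pi w_a\big)
\]
is a probability density with respect to the Haar measure on $G$. Draw $w\in G$ from this distribution.

Let $\ell_i\ne0$ and $\nu\ge1$. Expanding the product shows that $\E\,e^{2\pi\mathrm i\nu w_i}$ vanishes unless $\nu\ell_i=\sum_a\varsigma_a\ell_a$ for some $\varsigma\in\{0,\pm1\}^B$. In that case its modulus is $(\rho/2)^p$, where $p\ge1$ is the number of nonzero $\varsigma_a$. By linear independence, this happens for at most one $\nu$. In particular, $w_i$ has a density bounded by $2$.

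We now use $\langle y\rangle=\sum_{\nu\ge1}(-1)^{\nu+1}\sin(2\pi\nu y)/(\pi\nu)$ to estimate $\E\sum_i\langle w_i\rangle$. Pairs and zero forms contribute nothing. An unpaired form with $p\ge2$ contributes at least $-\rho^2/(4\pi)$. An unpaired form with $p=1$ satisfies $\nu\ell_i=\pm\ell_a$. Since $\ell_a$ is shortest we have $\nu=1$, and since the pairing is maximal the sign is $+$. Such a form contributes $\rho/(2\pi)$. Therefore
\[
\E\sum_i\langle w_i\rangle\ \ge\ \frac{\rho|B|}{2\pi}-\frac{\rho^2m}{4\pi}\ \ge\ \frac{\rho^2m}{4\pi}.
\]
Each index is critical with probability at most $8\theta$. The left-hand side of (b), viewed as a function on $G$, thus has expectation at least $(\rho^2/(8\pi)-8\theta)m$. It is continuous at almost every point, and the image of $V$ is dense in $G$. This gives (b).
\end{proof}

\section{The chain of reductions}\label{sec:red}

We now prove Theorem~\ref{thm:main}. Suppose that
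\begin{equation}\label{eq:contra}
\spt(b)>(2-\delta)m .
\end{equation}
We will impose finitely many upper bounds on $\delta$, all of them absolute, and reach a contradiction. Since $\spt(b)\le2m-1$, we have $m>1/\delta$, so $m$ is as large as we need.

\subsection{Passing to multiples of $b$}

Put $x_i=\lfloor\lambda_i\rfloor$ and $r_i=\{\lambda_i\}$. By~\eqref{eq:hilbert} we can write $\sum_ir_ih_i=g_1+\dots+g_k$ with columns $g_j$. Then $\spt(b)\le m+k$ and $k\le\sum_j\deg g_j=\sum_ir_i<m$. With~\eqref{eq:contra} this yields
\begin{equation}\label{eq:basic}
k<m,\qquad \sum_j(\deg g_j-1)\le\delta m,\qquad \sum_i(1-r_i)\le\delta m .
\end{equation}
Define $\Gamma\in\R^{m\times k}$ by $g_j=\sum_i\Gamma_{ij}h_i$, so that $\Gamma\one=r$.

A \emph{representation} of a vector $c$ is a pair $(y,t)\in\R^m_{\ge0}\times\R^k_{\ge0}$ with $c=\sum_iy_ih_i+\sum_jt_jg_j$. The representations of $Nb$ are the nonnegative pairs $(N\lambda-\Gamma t,\,t)$. For example, $(x,\one)$ represents $b$. Put
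\[
\phi(y)=[y\ge1]+\{y\},\qquad \Phi(y,t)=\sum_i\phi(y_i)+\sum_j\phi(t_j).
\]
Note that $\phi(y)\le\min\{y,2\}$. The next lemma lets us work with multiples of $b$, for which the coefficients can be moved much further.

\begin{lemma}\label{lem:scale}
For each positive integer $N$, every representation $z$ of $Nb$ has $\Phi(z)\ge2m-2N\delta m$.
\end{lemma}
\begin{proof}
For $N=1$, Lemma~\ref{lem:round} and~\eqref{eq:basic} give $\spt(b)\le\Phi(z)+\delta m$, and the claim follows from~\eqref{eq:contra}.

In general, let $S$ be the support of $z$. Consider the polytope of all tuples $(z^1,\dots,z^N)$ of representations of $b$ that sum to $z$. It contains $(z/N,\dots,z/N)$. On the coordinates in $S$ it is described by nonnegativity and $|S|+(N-1)m$ equations. Take a vertex, and let $p_e\ge1$ count the indices $a$ with $z^a_e>0$, for $e\in S$. Then $\sum_e(p_e-1)\le(N-1)m$. The inequality $\phi(y)+\phi(y')\le\phi(y+y')+2$ now gives
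\[
N(2m-2\delta m)\le\sum_a\Phi(z^a)\le\Phi(z)+2(N-1)m .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:two}
At most $4\delta m$ indices $i$ have $x_i\le1$.
\end{lemma}
\begin{proof}
Let $s$ be a vertex of the polytope $\{s\in[-1,1]^k: |(\Gamma s)_i|\le\min\{x_i,1\}\text{ for all }i\}$. At least $k$ of the $m+k$ coordinates of $(\Gamma s,s)$ are tight. Add the values of $\Phi$ at the two representations $(x\mp\Gamma s,\one\pm s)$. A coordinate whose value in $(x,\one)$ is $0$, $1$ or at least $2$ contributes at most $1$, $2$ or $3$, respectively. It contributes one less if it is tight. The total is thus at most $2k+3m-\#\{i:x_i\le1\}-k$. By Lemma~\ref{lem:scale} it is at least $4m-4\delta m$.
\end{proof}

Call a row $i$ \emph{good} if $x_i\ge2$ and $r_i\ge0.99$, and \emph{bad} otherwise. By~\eqref{eq:basic} and Lemma~\ref{lem:two}, at most $104\delta m$ rows are bad.

\subsection{Reduction to short rows}

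Codimensions of subspaces are taken in $\R^k$ from here on.

\begin{lemma}\label{lem:rows}
There are a subspace $U_0\subseteq\R^k$ of codimension at most $1000\sqrt\delta\,m$ and matrices $A,A'\in\R^{m\times k}$ such that $\Gamma s=As+A's$ for all $s\in U_0$. The rows of $A$ have $\ell_1$-norm at most $\frac54$, the rows of $A'$ have $\ell_2$-norm at most $\frac54\delta^{1/4}$, and the bad rows of both matrices are zero.
\end{lemma}
\begin{proof}
For a good row put $\mu_i=1-\frac23r_i\le0.34$. Consider the vectors $v\in[-\frac13,\frac13]^k$ with $(\Gamma v)_i=0$ for bad $i$ and $|(\Gamma v)_i|\le\mu_i$ for good $i$. Let $p(v)$ be the number of good rows that are tight. Among the vectors with $\|v\|_2^2\le p(v)/\sqrt\delta$, which include $0$, choose one that maximizes $p=p(v)$.

The representations of $b$ with $t=\frac13\one\pm v$ have $t_j<1$ and $y_i=x_i+\frac23r_i\mp(\Gamma v)_i\ge x_i$. Each tight good row has $y_i=x_i+1$ for one of the two signs. For the better sign, Lemma~\ref{lem:round} gives
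\[
\spt(b)\le m+\deg b-\sum_i\lfloor y_i\rfloor\le2m-p/2 .
\]
Hence $p\le2\delta m$.

Let $U_0$ consist of all $s$ with $v^Ts=0$, with $s_j=0$ whenever $|v_j|>\frac1{20}$, and with $(\Gamma s)_i=0$ whenever row $i$ is bad or tight. Its codimension is at most $1+800\sqrt\delta\,m+106\delta m\le1000\sqrt\delta\,m$. We claim that
\begin{equation}\label{eq:norm}
\|\Gamma s\|_\infty\le\tfrac54\max\big\{\|s\|_\infty,\ \delta^{1/4}\|s\|_2\big\}\qquad\text{for all }s\in U_0 .
\end{equation}
Suppose that $s$ violates this. Choose the sign of $s$ such that $(\Gamma s)_i(\Gamma v)_i\ge0$ for some $i$ maximizing $|(\Gamma s)_i|$. Increase $\alpha$ from $0$ until a new good row is tight for $v+\alpha s$. At that point $\alpha\|\Gamma s\|_\infty\le0.34$, and so $\|\alpha s\|_\infty\le0.272$ and $\|\alpha s\|_2^2\le1/\sqrt\delta$. It follows that $\|v+\alpha s\|_\infty\le\frac13$ and $\|v+\alpha s\|_2^2\le(p+1)/\sqrt\delta$. This contradicts the choice of $v$.

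The dual unit ball of the norm $\max\{\|s\|_\infty,\delta^{1/4}\|s\|_2\}$ is the convex hull of the $\ell_1$-ball of radius $1$ and the $\ell_2$-ball of radius $\delta^{1/4}$. Applying the Hahn--Banach theorem to each good row in~\eqref{eq:norm} gives $A$ and $A'$.
\end{proof}

\subsection{Rounding inside a subspace}

We use the partial colouring lemma in the following form. The original gives coordinates arbitrarily close to the boundary, and compactness gives the version below.

\begin{theorem}[Lovett and Meka~\cite{LM}]\label{thm:LM}
Let $z^0\in[0,1]^q$, let $v_1,\dots,v_M\in\R^q$, and let $c_1,\dots,c_M\ge0$ satisfy $\sum_l e^{-c_l^2/16}\le q/16$. Then there is a $z\in[0,1]^q$ with at least $q/2$ coordinates in $\{0,1\}$ such that $|v_l^T(z-z^0)|\le c_l\|v_l\|_2$ for all $l$.
\end{theorem}

\begin{lemma}\label{lem:pc}
For each $\eps\in(0,\frac12)$ there is a $\gamma(\eps)>0$ such that the following holds if $\delta$ is small enough in terms of $\eps$. Let $U\subseteq U_0$ be a subspace of codimension at most $\eps m/50$. Let $J\subseteq\{1,\dots,k\}$ and $\vartheta\in(0,1)$, and let $\mathcal F$ be a family of at most $e^{\gamma(\eps)m}$ subsets of $\{1,\dots,k\}$. Then there is an $s\in U\cap[-\vartheta,1-\vartheta]^k$, supported on $J$, such that
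\begin{enumerate}[(i)]
\item all but $\eps m$ of the indices $j\in J$ are \emph{extreme}, meaning that $s_j\in\{-\vartheta,1-\vartheta\}$;
\item $\sum_js_j=0$, so that at most $\vartheta k$ indices have $s_j=1-\vartheta$;
\item $\|A's\|_\infty\le\eps$, so that $\|\Gamma s\|_\infty\le\frac54\|s\|_\infty+\eps$;
\item $|\sum_{j\in X}s_j|\le\eps m$ for all $X\in\mathcal F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $L=\lceil\log_2(1/\eps)\rceil$ and $\gamma(\eps)=\eps^2/(16L^2)$. Start at $s=0$. While the number $q$ of non-extreme indices in $J$ exceeds $\eps m$, apply Theorem~\ref{thm:LM} to these coordinates of $s+\vartheta\one$. Use the threshold $0$ for $\one$ and for a basis of $U^\perp$. Use $c=\frac45\eps\delta^{-1/4}/L$ for the rows of $A'$, and $\eps\sqrt m/L$ for the indicator vectors of the sets in $\mathcal F$. The sum in Theorem~\ref{thm:LM} is at most $\eps m/50+2+me^{-c^2/16}$, which is below $q/16$ for small $\delta$. There are at most $L$ rounds, and adding up their errors gives (iii) and (iv).
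\end{proof}

\subsection{Reduction to sparse columns}

\begin{lemma}\label{lem:cols}
Let $\sigma,\eta\in(0,1)$. If $\delta$ is small enough in terms of $\sigma$ and $\eta$, then at most $\eta m$ columns of $A$ have more than $24$ entries of absolute value at least $\sigma$.
\end{lemma}
\begin{proof}
Suppose not, and mark $24$ such entries in each of these columns. Put each of these columns into a set $J$ independently with probability $p=\sigma/5$. Call a marked entry $(i,j)$ \emph{isolated} if $j\in J$ and $\sum_{j'\in J\setminus\{j\}}|A_{ij'}|\le\sigma/2$. By Markov's inequality, a marked entry is isolated with probability at least $p/2$. So we can fix $J$ such that the number $K$ of isolated entries satisfies
\[
K/4-2|J|\ge p\eta m .
\]
Isolated entries lie in distinct rows.

Put $\eps=p\eta/20$ and apply Lemma~\ref{lem:pc} twice with $U=U_0$. This gives $s$ supported on $J$, with $\vartheta=\frac12$, and $s'$ supported on the complement of $J$, with $\vartheta=\eps$. Let $M=8/\sigma$ and $N=\lceil2M/\eps\rceil$. For $\zeta$ uniformly distributed in $[-1,1]$, set
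\[
t=M(\one+\zeta s+s'/\eps),\qquad y=N\lambda-\Gamma t .
\]
Then $t\ge0$. In a bad row we have $(\Gamma t)_i=Mr_i\le N\lambda_i$. In a good row we have $(\Gamma t)_i\le4M/\eps\le N\lambda_i$. So $(y,t)$ is a representation of $Nb$. At most $|J|+2\eps m$ of the $t_j$ are nonzero.

At least $K-24\eps m$ isolated entries $(i,j)$ have $|s_j|=\frac12$. For each of them, $|(\Gamma s)_i|\ge\sigma/2-\sigma/4-\eps\ge\sigma/8$. Thus $y_i$ is uniformly distributed on an interval of length at least $2$, and $\E\{y_i\}\le\frac34$. Consequently
\[
\E\,\Phi(y,t)\le2m-\tfrac14(K-24\eps m)+2|J|+4\eps m\le2m-\tfrac12p\eta m .
\]
Since $N$ depends only on $\sigma$ and $\eta$, this contradicts Lemma~\ref{lem:scale} for small $\delta$.
\end{proof}

\subsection{Separating the rational part}

We now fix the remaining constants. Let
\[
\rho=10^{-5},\qquad \tau=10^{-30},\qquad q^*=\tau^{-24},\qquad \eps_0=\tau^2/3 .
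\]
Choose $\eta\le\eps_0/150$ so small that an $m$-element set has at most $e^{\gamma(\eps_0)m}$ subsets of size at most $6\eta m$. Put $\sigma=\eta\,\tau^2/(8{q^*}^2)$. The constant $\delta$ is chosen after all of these.

Call an entry of $A$ \emph{large} if its absolute value is at least $\sigma$. Call a column \emph{dense} if it has more than $24$ large entries. For a column $j$ that is not dense, Dirichlet's theorem gives an integer $1\le q_j\le q^*$ and writes each large entry as
\[
A_{ij}=Z_{ij}+D_{ij},\qquad q_jZ_{ij}\in\Z,\qquad |D_{ij}|\le\tau/q_j .
\]
All other entries of $Z$ and $D$ are zero, and $q_j=1$ for dense columns. We say that column $j$ \emph{touches} row $i$ if $Z_{ij}\ne0$ or $D_{ij}\neq0$. Each column touches at most $24$ rows.

Let $R$ be the sum of $A'$ and the matrix formed by the entries of $A$ that are not large. Its rows have $\ell_2$-norm at most $\sqrt{5\sigma/4}+\frac54\delta^{1/4}\le2\sqrt\sigma$. Hence at most $\eta m$ singular values of $R$ exceed $\sqrt{4\sigma/\eta}$. Let $U$ consist of the $s\in U_0$ that vanish on the dense columns and are orthogonal to the right singular vectors for these singular values. With Lemma~\ref{lem:cols} we arrive at the following situation.

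\begin{mdframed}
The subspace $U$ has codimension at most $d=\lfloor3\eta m\rfloor$, and every $s\in U$ satisfies
\begin{equation}\label{eq:split}
\Gamma s=Zs+Ds+Rs,\qquad \|Rs\|_2^2\le\frac{4\sigma}{\eta}\,\|s\|_2^2 .
\end{equation}
\end{mdframed}

We will have to round a vector of $U$ without leaving $U$, and a few coordinates must absorb the rounding error. A set $Y\subseteq\{1,\dots,k\}$ \emph{covers} the index $j$ if $e_j-c\in U$ for some $c$ supported on $Y$ with $\|c\|_2\le1$. In particular, $Y$ covers its own elements.

\begin{lemma}\label{lem:cover}
There are a representation $(y^0,t^0)$ of $b$ and a set $Y$ with $|Y|\le2d$ such that
\begin{enumerate}[(i)]
\item $t^0_j=1$ for $j\in Y$, and $\sum_jt^0_j\le\tau m$;
\item $y^0_i\ge1$ for all good rows $i$;
\item $Y$ covers all but $\tau m$ indices.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that every set $X$ of indices is covered by a subset $Y$ of size at most $2d$. This is clear if $|X|\le2d$. Otherwise, let $\beta_1,\dots,\beta_k\in\R^d$ be the columns of a matrix with kernel $U$. For $Y\subseteq X$ put $G_Y=\sum_{l\in Y}\beta_l\beta_l^T$, viewed as an operator on the span of $\{\beta_l:l\in X\}$. Choose $Y$ of size $2d$ with $\det G_Y$ maximal.

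For $j\in X\setminus Y$, let $G=G_{Y\cup\{j\}}$ and $\pi_l=\beta_l^TG^{-1}\beta_l$ for $l\in Y\cup\{j\}$. These $2d+1$ numbers sum to at most $d$. Deleting $l$ multiplies $\det G$ by $1-\pi_l$, so $\pi_j$ is the smallest of them, and $\pi_j<\frac12$. The vector with entries $c_l=\beta_l^TG_Y^{-1}\beta_j$ for $l\in Y$ satisfies $\sum_lc_l\beta_l=\beta_j$ and $\|c\|_2^2=\pi_j/(1-\pi_j)<1$. So $Y$ covers $j$.

Next, for each set $Y$ of size at most $2d$, put the set of indices not covered by $Y$ into a family $\mathcal F$. By the choice of $\eta$, Lemma~\ref{lem:pc} applies to $U$ and $\mathcal F$ with $\eps=\eps_0$, $\vartheta=\tau$ and $J=\{1,\dots,k\}$. With the resulting $s$, put $t^0=\tau\one+s$ and $y^0=\lambda-\Gamma t^0$. In a bad row, $y^0_i=\lambda_i-\tau r_i\ge0$. In a good row, $y^0_i\ge2.99-\tau-\frac54-\eps_0\ge1$.

Let $Y$ be a subset of $X=\{j:t^0_j=1\}$ of size at most $2d$ that covers $X$. Suppose that at least $\tau m$ indices are not covered by $Y$. Their entries in $t^0$ sum to at least $\tau^2m-\eps_0m=2\eps_0m$. At most $\eps_0m$ entries of $t^0$ are fractional, so one of these indices lies in $X$. This is a contradiction.
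\end{proof}

Let $V$ consist of the $s\in U$ that vanish on all indices not covered by $Y$. It has codimension at most $2\tau m$. We apply Theorem~\ref{thm:dich}, with $\theta=2\sqrt\tau$, to the forms
\[
\ell_i(s)=(\Gamma s-Zs)_i,\qquad s\in V,\quad i=1,\dots,m .
\]
It remains to show that both alternatives are impossible.

\subsection{The forms cancel in pairs}

In case (a) we obtain a subspace of $V$ of codimension at most $(\rho+2\tau)m\le2\rho m$. Apply Lemma~\ref{lem:pc} to it with $\eps=10^{-3}$, $\vartheta=\frac25$ and $J=\{1,\dots,k\}$, and put $v=\frac52s$. The extreme entries of $v$ are $-1$ and $\frac32$. With $N=2\cdot q^*!$, set
\[
t=N(\one+v),\qquad y=N(x-\Gamma v).
\]
The vector $\Gamma v$ vanishes in the bad rows, and $\|\Gamma v\|_\infty\le\frac{15}8+\frac52\eps<2$. Hence $(y,t)$ is a representation of $Nb$. For extreme $j$ the entry $t_j$ is an integer, and it is nonzero for at most $\frac25k$ such indices. So $\sum_j\phi(t_j)\le\frac25m+2\eps m$.

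At most $24\eps m$ rows are touched by a non-extreme column. In every other row, $N(Zv)_i$ is an integer, and thus $y_i\equiv-N\ell_i(v)\pmod1$. If such a row is unpaired, then $\{y_i\}=0$. If two such rows form a pair, then $\{y_i\}+\{y_{i'}\}\le1$. Therefore $\sum_i\{y_i\}\le\frac12m+24\eps m$, and
\[
\Phi(y,t)\le\big(1+\tfrac12+\tfrac25+26\eps\big)m<1.93\,m .
\]
As $N$ is an absolute constant, this contradicts Lemma~\ref{lem:scale} for small $\delta$.

\subsection{The forms are biased}

In case (b) we split a lattice point off from $b$. The following refinement of Lemma~\ref{lem:round} charges only half of its degree. Put $\psi(y)=\{y\}+\frac12\,[\,\{y\}<\frac12\,]$, and note that $\psi<1$.

\begin{lemma}\label{lem:half}
Let $u\in\cone(W)\cap\Z^m$ and let $(y,t)$ be a representation of $b-u$. Then
\[
\spt(b)\le m+\delta m+\tfrac12\deg u+\sum_i\psi(y_i)+\sum_j\phi(t_j).
\]
\end{lemma}
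\begin{proof}
Write $u=w_1+\dots+w_q$ with columns $w_l$. For $z\in\R^q$ define $z'\in\R^m$ by $\sum_lz_lw_l=\sum_iz'_ih_i$. Put $\mu_i=1-\{y_i\}$ if $\{y_i\}\ge\frac12$, and $\mu_i=0$ otherwise. Let $z$ be a vertex of the polytope $\{z\in[-1,1]^q:|z_i'|\le\mu_i\text{ for all }i\}$. At least $q$ coordinates of $(z,z')$ are tight. Apply Lemma~\ref{lem:round} to both expressions
\[
b=\sum_l(1\pm z_l)w_l+\sum_i(y_i\mp z_i')h_i+\sum_jt_jg_j
\]
and add the two bounds.

The column $w_l$ contributes at most $1+\deg w_l$, and the column $h_i$ contributes at most $2+2\psi(y_i)$. In both cases the bound drops by one if the coordinate is tight. (If $\{y_i\}<\frac12$, the coordinate is always tight, and the extra term in $\psi$ pays for this.) By~\eqref{eq:basic}, the $g_j$ contribute at most $2\sum_j\phi(t_j)+2\delta m$. The $q$ tight coordinates cancel the $q$ ones from the $w_l$, and dividing by two gives the claim.
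\end{proof}

Let $v\in V$ be the point from Theorem~\ref{thm:dich}(b). For each $j\notin Y$ with $v_j\neq0$, choose $c^j$ supported on $Y$ with $\|c^j\|_2\le1$ and $e_j-c^j\in U$. Round these entries $v_j$ independently to an adjacent multiple $v_j+f_j$ of $q_j$, such that $\E f_j=0$. Put
\[
s=v+\sum_jf_j\,(e_j-c^j).
\]
Then $s\in V$, and $s_j\in q_j\Z$ for all $j\notin Y$. Moreover $\E\|s-v\|_2^2\le2{q^*}^2m$, so~\eqref{eq:split} and the choice of $\sigma$ give $\E\|R(s-v)\|_2^2\le\tau^2m$.

In a row that is not touched by $Y$, we have $(D(s-v))_i=\sum_jD_{ij}f_j$. The expected squares of these numbers sum to at most $24\tau^2m$. We can therefore fix an outcome with
\begin{equation}\label{eq:err}
\sum_{i\text{ not touched by }Y}\big(\ell_i(s)-\ell_i(v)\big)^2\le50\,\tau^2m .
\end{equation}

Put $\xi_i=\{(\Gamma s)_i\}$ and $\alpha_j=\{-s_j\}$. Since $\sum_i(\Gamma s)_ih_i-\sum_js_jg_j=0$, the vector
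\[
u=\sum_i\xi_ih_i+\sum_j\alpha_jg_j
\]
is an integer point of the cone. We have $\xi_i=0$ in the bad rows and $\alpha_j=0$ outside $Y$. By Lemma~\ref{lem:cover}, the pair $(y^0-\xi,\,t^0-\alpha)$ is thus a representation of $b-u$. Also $\deg u\le\sum_i\xi_i+|Y|+\delta m$ and $|Y|\le\tau m$. Lemma~\ref{lem:half} now gives
\begin{equation}\label{eq:final}
\spt(b)\le m+3\tau m+\sum_i\kappa_i,\qquad\text{where }\ \kappa_i=\tfrac12\xi_i+\psi(y_i^0-\xi_i).
\end{equation}

Let $\omega_i=1-\{y^0_i\}$. Lemma~\ref{lem:scale}, applied to $(y^0,t^0)$, shows that $\sum_i\omega_i\le\tau m+2\delta m\le2\tau m$. Call a row \emph{irregular} if it is touched by $Y$, or if $|\ell_i(s)-\ell_i(v)|>\sqrt\tau$, or if $\omega_i>\sqrt\tau$. By~\eqref{eq:err}, there are at most $(24\tau+50\tau+2\sqrt\tau)m$ irregular rows. Every row that is not irregular satisfies $\xi_i\equiv\ell_i(s)\pmod1$. We bound $\kappa_i$ in three cases.

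\begin{enumerate}[A)]
\item The row is irregular or critical at $v$. Then $\kappa_i<\frac32\le2-\frac12\langle\ell_i(v)\rangle$.
\item The row is not irregular and $\ell_i=0$ on $V$. Then $\xi_i=0$, so $\kappa_i\le1=1-\frac12\langle\ell_i(v)\rangle$.
\item In the remaining case, $\xi_i$ has distance more than $\sqrt\tau\ge\omega_i$ from $\frac12\Z$. Hence $\{y^0_i-\xi_i\}=1-\omega_i-\xi_i$, and this number is below $\frac12$ exactly if $\xi_i>\frac12$. It follows that
\[
\kappa_i\le1-\tfrac12\langle\xi_i\rangle\le1-\tfrac12\langle\ell_i(v)\rangle+\tfrac12\sqrt\tau .
\]
\end{enumerate}
We insert these bounds into~\eqref{eq:final} and use Theorem~\ref{thm:dich}(b) with $9\theta=18\sqrt\tau$. This gives
\[
\spt(b)\le2m-\Big(\frac{\rho^2}{8\pi}-21\sqrt\tau\Big)m\le(2-10^{-12})\,m ,
\]
which contradicts~\eqref{eq:contra}. The proof of Theorem~\ref{thm:main} is complete. \qed

\section{Dual solutions and normal polytopes}\label{sec:cons}

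The quantity $\spt$ is additive under direct sums of cones, so $\mathrm{CR}$ is superadditive and $\mathrm{CR}(m)/m$ converges. By~\cite{BGHMW} and Theorem~\ref{thm:main}, the limit lies in $[7/6,\,2-\delta]$. Its value remains open.

Cook, Fonlupt and Schrijver~\cite{CFS} applied their bound to totally dual integral systems. Their argument carries over.

\begin{corollary}
Let $Mz\le f$ be a totally dual integral system with $M$ integral that describes a full-dimensional polyhedron in $\R^m$. For every $c\in\Z^m$ for which $\max\{c^Tz:Mz\le f\}$ is finite, the dual program has an integral optimal solution with at most $(2-\delta)m$ nonzero entries.
\end{corollary}
\begin{proof}
The rows of $M$ that are tight on a minimal optimal face form a Hilbert basis~\cite[Theorem~22.5]{Schrijver}. Their cone contains $c$, and it is pointed because the polyhedron is full-dimensional. Every way of writing $c$ as a nonnegative combination of these rows is an optimal dual solution. Now apply Theorem~\ref{thm:main}.
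\end{proof}

A lattice polytope $P\subseteq\R^d$ is \emph{normal} if, for each positive integer $N$, every integer point of $NP$ is a sum of $N$ integer points of $P$.

\begin{corollary}
If $P\subseteq\R^d$ is normal, then these sums can be chosen with at most $(2-\delta)(d+1)$ distinct summands.
\end{corollary}
\begin{proof}
The vectors $(z,1)$ with $z\in P\cap\Z^d$ form a Hilbert basis of a pointed cone in $\R^{d+1}$. Apply Theorem~\ref{thm:main} to $(b,N)$ for $b\in NP\cap\Z^d$.
\end{proof}

\end{document}
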